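# Almost every rough initial datum is wild for the three-dimensional Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Initial data with infinitely many admissible $C^\theta$ solutions of the Euler equations, $\theta<1/3$, are known to be dense in $L^2(\mathbb T^3)$. We replace density by openness and by full measure. For every $H<1$, a Gaussian field with Hurst exponent $H$ is almost surely wild, with solutions in $C^\theta$ for all $\theta<\min(H,1/3)$. The same conclusion holds on an open subset of $C^H$ whose closure contains all smooth data. Wild data are also prevalent in $W^{s,p}$ for $p\ge2$ and $0\le s<1+3/p$, that is, up to the threshold of local well-posedness.

## 1. Introduction

We consider
$$\partial_tv+\operatorname{div}(v\otimes v)+\nabla p=0,\qquad \operatorname{div}v=0,\qquad v(0)=v_0$$
on $\mathbb T^3\times[0,1]$, where $\mathbb T^3=\mathbb R^3/\mathbb Z^3$. All velocity fields, and all spaces of velocity fields, are divergence-free. A weak solution is *admissible* if $\|v(t)\|_2\le\|v_0\|_2$. A datum is *wild* if it has infinitely many admissible solutions, and *wild in $C^\theta$* if these can be taken in $L^\infty_tC^\theta_x$.

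### Previous results

Wild data are dense in $L^2$ [SW]. Daneri and Székelyhidi [DS] proved that data wild in $C^\theta$ are dense in $L^2$ for $\theta<1/5$. Daneri, Runa and Székelyhidi [DRS] reached $\theta<1/3$. Isett [I2] obtained density in $C^0$ for $\theta<1/15$, locally in time and with local energy conservation. In these results the datum is itself produced by convex integration.

Smoother wild data are known in special cases. Mengual [M] treated planar power-law vortices. Cheskidov, Zeng and Zhang [CZZ] found classes of wild data in $C^{1-\kappa}$ and $W^{1,p}$ in every dimension. Their data are stationary solutions, and their wild solutions lie in $C_tL^2$. In the plane, Choi [Ch] and Coiculescu [Co] obtained non-uniqueness with $L^p$ vorticity for particular data. In the opposite direction, a Baire-generic $L^2$ datum in two dimensions has a unique admissible solution [G].

To my knowledge, no open set of wild data was known, nor any result for almost every datum.

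### New results

Call $v_0\in L^2$ *strongly wild* if there are $a,c_0>0$ such that, for every $c\in[0,c_0]$, some weak solution $v\in C([0,1];L^2)$ with datum $v_0$ satisfies
$$\|v(t)\|_2^2=\|v_0\|_2^2-ct^a\qquad(0\le t\le1).$$
These solutions are admissible, and any two of them differ at every positive time. We say *strongly wild in $C^\theta$* if they can be taken in $L^\infty_tC^\theta_x$.

Let
$$g_H=\sum_{k\in\mathbb Z^3\setminus\{0\}}|k|^{-H-3/2}\,\xi_k\,e^{2\pi ik\cdot x},$$
where the $\xi_k$ are standard complex Gaussian vectors in $k^\perp$, independent except that $\xi_{-k}=\overline{\xi_k}$. The value $H=1/3$ gives the Kolmogorov spectrum.

A subset of a Banach space is *prevalent* [HSY] if it contains a Borel set all of whose translates have full measure for one compactly supported probability measure. This extends "Lebesgue almost every" to infinite dimensions. Prevalent sets are dense.

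**Theorem 1.**

(a) *Let $0<H<1$, $f\in C^H$ and $\lambda>0$. Almost surely, $f+\lambda g_H$ is strongly wild in $C^\theta$ for every $\theta<\min(H,1/3)$.*

(b) *Let $0<H<1$. There is an open subset of $C^H$, whose $C^H$-closure contains every smooth field, all of whose elements are strongly wild in $C^\theta$ for every $\theta<\min(H,1/3)$.*

(c) *Let $2\le p<\infty$ and $0\le s<1+3/p$. Strongly wild data are prevalent in $W^{s,p}$, in particular in $L^2$. If $s<1$, $0<\theta<\min(s,1/3)$ and $p\ge p_0(s,\theta)$, then data strongly wild in $C^\theta$ are prevalent in $W^{s,p}$.*

Each part implies the density theorems of [DS] and [DRS]. Up to endpoints, the ranges of $H$, $s$ and $\theta$ cannot be extended upwards:

- For $H>1$ or $s>1+3/p$ there is a local classical solution, and weak–strong uniqueness [BDS] excludes strong wildness.
- Solutions cannot be uniformly smoother than their datum.
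- For $\theta>1/3$ energy is conserved [CET].

We make no claim about the local energy inequality, or about non-uniqueness of conservative solutions with $\theta>1/3$.

Theorem 1 follows from a deterministic criterion. For $\beta\in(0,1)$ and a field $f$ on $\mathbb R^3$, define the seminorm
$$\|f\|_*=\sup_{\rho=1,2,4,\dots}\rho^{-\beta}\inf_{c\in\mathbb R^3}\Big(\frac1{|B_\rho|}\int_{B_\rho}|f-c|^2\Big)^{1/2}.$$
Let $S(y)=\sin(2\pi y_1)e_2$. Given $H\in(-3/2,1)$, take $\beta=(3+H)/4$, so that $\beta>\max(H,0)$. Let $\eta=\eta(H)>0$ be the constant fixed in Proposition 5.

For $d\in[0,3]$, call $v_0\in L^2$ **$(H,d)$-rough** if, for some $M>0$, the sets
$$E_r=\Big\{x\in\mathbb T^3:\ \Big\|\frac{v_0(x+r\,\cdot)}{Mr^H}-S\Big\|_*\le\eta\Big\}$$
satisfy the following: for each $d'>d$, we have $|E_r|\ge r^{d'}$ for all sufficiently small $r=2^{-j}$. Thus at each scale the datum need only resemble a shear on a small set.

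**Theorem 2.** *Every $(H,d)$-rough datum is strongly wild. There is an absolute constant $K_*$ such that, if moreover $v_0\in C^{\alpha_0}$ with $0<\alpha_0\le H$, then $v_0$ is strongly wild in $C^\theta$ whenever*
$$0<\theta<\min\Big(\frac13,\ \alpha_0-K_*\Big[\frac{2H+d}{1-H}-\frac{2\alpha_0}{1-\alpha_0}\Big]\Big).$$

### Method

We damp the Euler equations by a stress whose mass is tied to the energy already lost. If little energy is lost, the strain is controlled. A local stability estimate then shows that some of the shears in the datum survive, and this forces a large strain. So a definite amount of energy must be lost, and it pays for the oscillations that replace the stress.

Artificial dissipation is used to pay for a Reynolds stress in [CZZ]. Our local estimate is in the spirit of the local energy method [LR]. Section 5 uses the Mikado flows of [DS], shifted to be disjoint as in [DK]. It also uses temporal correctors in the spirit of [CL, GR] and a commutator identity from the gluing method [I1, BDSV].

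### Notation and quoted results

We write $\nabla^su$ for the symmetric gradient and $\mathbb P$ for the Leray projection. The usual inverse divergence $\mathcal R$ is a multiplier of order $-1$ with symmetric trace-free values [DS]. Matrices carry the Frobenius norm.

Fix a radial $\chi\in C_c^\infty(B_2;[0,1])$ equal to $1$ on $B_1$. Put $\phi=\chi/\int\chi$, $\phi_\delta=\delta^{-3}\phi(\cdot/\delta)$ and $u_\delta=\phi_\delta*u$.

We call $(v,R)$ a *pair* if $R$ is symmetric and
$$\partial_tv+\operatorname{div}(v\otimes v+R)+\nabla p=0$$
for some periodic $p$. Adding a scalar function times $\mathrm{Id}$ to $R$ gives another pair.

We use two published results. In both, $(v,R+\sigma(t)\mathrm{Id})$ is a pair that is smooth for $0<t\le1$, with $\operatorname{tr}R=0$, $|R|<\sigma$, $\sigma(0+)=0$ and $v\in C([0,1];L^2)$.

**(I)** ([DLS], in the form of [W, Theorem 2], with energy density $\frac12(|v|^2+3\sigma)$.) There is a weakly continuous weak solution $\tilde v$ with $\tilde v(0)=v(0)$ and $\|\tilde v(t)\|_2^2=\|v(t)\|_2^2+3\sigma(t)$ for all $t$.

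**(II)** ([DRS, Definition 3.3 and Proposition 3.2], arXiv numbering.) Let $0<\theta<\theta'<1/3$, $\gamma'>0$ and $\frac{1-3\theta'}{2\theta'}<\nu<\frac{1-3\theta}{2\theta}$. There is $\delta_0>0$ with the following property. Suppose that $v,p,R$ are continuous up to $t=0$, that $v(0)\in C^{\theta'}$, and that for some $C\ge1$ and $\alpha'\in(0,1)$,
$$\sigma\le\delta_0,\qquad |R|\le\sigma^{1+\gamma'},\qquad\|v\|_{C^{1,\alpha'}}\le C\sigma^{-1-\nu},\qquad|\sigma'|\le C\sigma^{-\nu}.$$
Then $\tilde v$ in (I) can be taken in $L^\infty_tC^\theta_x$.

Since its norm is continuous, $\tilde v$ lies in $C([0,1];L^2)$.

## 2. A damped flow

Fix $v_0\in L^2$, $a>0$ and $t_0\in(0,1]$. For a time-dependent field $u$ put
$$D(t)=\tfrac12\big(\|v_0\|_2^2-\|u(t)\|_2^2\big),\qquad b(t)=\min(t,t_0)^a+\frac{D(t)}{100},$$
$$\Lambda(t)=\max\big(1/t,\|\nabla^su(t)\|_\infty\big),\qquad L(\tau)=\int_0^1(\tau\Lambda(\tau s))^{4/5}ds .$$

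**Lemma 3.** *There is a pair $(u,-\Sigma)$, where $u\in C([0,1];L^2)$, $u(0)=v_0$, and $\Sigma(t)$ is a matrix-valued measure of total variation $\|\Sigma(t)\|$, such that $\Lambda\in L^1_{\rm loc}(0,1]$ and*
$$\|\Sigma\|\le b,\qquad D(t)=\int_0^t\Lambda\|\Sigma\|,\qquad D'\ge b\,(\Lambda-1/t),\tag{1}$$
$$\Lambda|\Sigma|_\delta-\Sigma_\delta:\nabla^su_\delta\to0\quad\text{in }L^1_{\rm loc}(\mathbb T^3\times(0,1])\text{ as }\delta\to0,\tag{2}$$
$$L(\tau)\le C(1+a)\log\big(2+D(\tau)/\tau^a\big)\quad\text{for }\tau\le t_0.\tag{3}$$
*The constant $C$ is absolute.*

*Proof.* For $n\ge2$, solve the Galerkin system on the modes $|k|\le n$ with stress
$$\Sigma_n=b_n\vartheta_n\Lambda_n^{1-n}|\nabla^su_n|^{n-2}\nabla^su_n,$$
where
$$\Lambda_n=\|\nabla^su_n\|_{L^n},\qquad\vartheta_n=\min\big(1,n(t\Lambda_n-1)_+\big).$$
Here $b_n$ and $D_n$ are formed from $u_n$. Peano's theorem gives a solution. It is global because $D_n'=b_n\vartheta_n\Lambda_n\ge0$. Hölder's inequality gives $\|\Sigma_n\|\le b_n\vartheta_n$, so
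$$D_n'\ge\frac{\|\Sigma_n\|}t+b_n\Big(\Lambda_n-\frac{1+1/n}t\Big)_+ .$$

Thus $u_n$ is bounded in $L^\infty L^2\cap L^1_{\rm loc}((0,1];H^1)$, and $\partial_tu_n$ is bounded in $L^\infty H^{-3}$. A subsequence converges in $C([0,1];H^{-1})$. By interpolation it converges in $L^2_{t,x}$, and we may assume convergence in $L^2$ for a.e. $t$. We may also assume that $\Sigma_n\to\Sigma$ weakly* in the dual of $L^1_tC_x$. The limit is a pair with $\|\Sigma\|\le b$.

Since $\Lambda_n\ge\|\nabla^su_n\|_{L^q}$ for $n\ge q$, we have $\liminf\Lambda_n\ge\|\nabla^su\|_\infty$. Lower semicontinuity and Fatou's lemma give, for a.e. $t_1<t_2$,
$$D(t_2)-D(t_1)\ge\int_{t_1}^{t_2}\Big(\frac{\|\Sigma\|}t+b\Big(\Lambda-\frac1t\Big)\Big)\ge\int_{t_1}^{t_2}\Lambda\|\Sigma\|.\tag{4}$$
In particular $\Lambda\in L^1_{\rm loc}(0,1]$.

Let $R^\delta=(u\otimes u)_\delta-u_\delta\otimes u_\delta$. Then $\|R^\delta(t)\|_1\to0$ boundedly, and
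$$-\frac{d}{dt}\frac12\|u_\delta\|_2^2=\int(\Sigma_\delta-R^\delta):\nabla^su_\delta.$$
Hence, for all $0<t_1<t_2$,
$$D(t_2)-D(t_1)=\lim_{\delta\to0}\int_{t_1}^{t_2}\!\!\int\Sigma_\delta:\nabla^su_\delta .$$
But $|\Sigma_\delta:\nabla^su_\delta|\le\Lambda|\Sigma|_\delta$. So $D$ is locally absolutely continuous, equality holds in (4), and (2) follows. Weak continuity and $D\ge0$ give $D(0+)=0$. This proves (1) and the strong continuity of $u$.

For $s=2^{-k}\tau$, $k\ge1$, the last inequality in (1) yields
$$\int_s^\tau\Lambda\le k\log2+100\log\big(1+D(\tau)/s^a\big).$$
Apply Hölder's inequality on each interval $[2^{-k},2^{1-k}]$ in the definition of $L$. This gains a factor $2^{-k/5}$, and summation gives (3). ∎

## 3. Local stability

To work *in units $(r,\tau)$* means to rescale length by $r$ and time by $\tau$. Thus $u$ becomes $\frac\tau ru(r\,\cdot,\tau\,\cdot)$, and stress and energy densities are multiplied by $\tau^2/r^2$. The function $\Lambda$ becomes $\tau\Lambda(\tau\,\cdot)\ge1$. We keep the same letters and regard all fields as periodic on $\mathbb R^3$. Note that $\int_0^1\Lambda^{4/5}=L(\tau)$ in these units.

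**Lemma 4.** *Let $0<\beta<1$ and $0\le A\le A_1$. In units $(r,\tau)$, let $X$ be a trajectory of $\phi*u$, and put*
$$w(y,t)=u(X(t)+y,t)-\dot X(t)-AS(y),$$
$$Q(t)=\sup_\rho\rho^{-3-2\beta}\int_0^t\Lambda\,|\Sigma|(B_\rho(X))\,ds,\qquad Q_0=\sup_\rho\rho^{-3-2\beta}\int_0^1|\Sigma|(B_\rho(X))\,ds,$$
*where $\rho=1,2,4,\dots$. Let $n_0^2=\|w(0)\|_*^2+AQ_0$. There is $C=C(\beta,A_1)$ such that, if $n_0\le C^{-1}L(\tau)^{-5}$, then*
$$\|w(t)\|_*^2+Q(t)\le Cn_0^2\qquad(0\le t\le1).$$

*Proof.* We work in the frame centred at $X$. Put $W=AS$ and $n(t)=\|w(t)\|_*$. By periodicity and Lemma 3, $n$ is continuous and $Q$ is finite.

Let $\chi^\rho=\chi(\cdot/\rho)$, let $m^\rho$ be the $\chi^\rho$-weighted mean of $w$, and put $w^\rho=w-m^\rho$. Since $S$ is odd, $m^1=0$. Comparing consecutive means gives
$$|m^\rho|\le Cn\rho^\beta,\qquad\int_{B_\rho}|w|^2\le Cn^2\rho^{3+2\beta},\qquad n^2\asymp\sup_\rho\rho^{-3-2\beta}\int\chi^\rho|w^\rho|^2.\tag{5}$$
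We argue on an initial time interval on which $n\le n_1$, where $n_1\le1$ will be chosen below.

*Pointwise bounds.* On a ball of radius $s$, Korn's inequality in $W^{1,6}$ and Morrey's inequality give
$$\|f\|_\infty+s^{1/2}[f]_{C^{1/2}}\le C\big(s^{-3/2}\|f\|_2+s\|\nabla^sf\|_\infty\big).$$
The field $\hat w=\rho^{-1}w^\rho(\rho\,\cdot)$ satisfies $\|\hat w\|_{L^2(B_5)}\le Cn$ and $|\nabla^s\hat w|\le C\Lambda$. Taking $s=(n/\Lambda)^{2/5}$, we get
$$\|\hat w\|_{C^{1/2}(B_4)}\le C\lambda,\qquad\lambda:=n^{1/5}\Lambda^{4/5}\ge n.\tag{6}$$
In particular $|w|+|w^\rho|\le C\rho\lambda$ on $B_{4\rho}$.

*The pressure.* The function $f=\operatorname{div}(\chi^\rho w^\rho)=w^\rho\cdot\nabla\chi^\rho$ is supported in $B_{2\rho}$. Its moments of order zero and one vanish, because $\int\chi^\rho w^\rho=0$. Let $G=\nabla^2\Delta^{-1}f$ on $\mathbb R^3$. Plancherel's theorem, the Schauder estimate with (6), and Taylor expansion of the kernel give
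$$\|G\|_2\le Cn\rho^{1/2+\beta},\qquad\|G\|_\infty\le C\lambda,\qquad|G(y)|\le\frac{Cn\rho^{4+\beta}}{|y|^5}\quad(|y|\ge4\rho).\tag{7}$$

*The energy identity.* Since $W\cdot\nabla W=0$,
$$\partial_tw+\ddot X+(W+w)\cdot\nabla w+w\cdot\nabla W+\nabla p=\operatorname{div}\Sigma,$$
$$\Delta p=\operatorname{div}\operatorname{div}(\Sigma-w\otimes w-2w\otimes W).$$
Test the first equation with $\chi^\rho w^\rho$. Terms that are constant in space drop out, and we obtain
$$\begin{aligned}\frac12\frac d{dt}\int\chi^\rho|w^\rho|^2+\Lambda\int\chi^\rho\,d|\Sigma|
={}&\frac12\int|w^\rho|^2(W+w)\cdot\nabla\chi^\rho-\int\chi^\rho w^\rho\cdot(w\cdot\nabla)W\\
&-\int G:(w\otimes w+2w\otimes W)\\
&+\int\big(\chi^\rho\nabla^sW-w^\rho\otimes\nabla\chi^\rho+G\big):d\Sigma.\end{aligned}\tag{8}$$

To justify (8), first compute with $u_\delta$, the stress $\Sigma_\delta-R^\delta$, and the same path $X$. The pressure is then bounded and $\Delta^{-1}f=O(|y|^{-3})$, so there are no boundary terms at infinity. Now let $\delta\to0$. The dissipation converges by (2). The other terms converge because $\Lambda\|R^\delta\|_1\to0$ in $L^1_{\rm loc}$, and $u_\delta\to u$ in $C_tL^2\cap L^1_{\rm loc}C^{1/2}$. For the last convergence, use Korn's inequality in the form $[u]_{C^{3/4}}\le C_r\Lambda$.

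*Estimates.* By (5)–(7), the first two integrals on the right of (8), and the part of the third over $B_{4\rho}$, are at most $C(1+\lambda)n^2\rho^{3+2\beta}$. The rest of the third is at most
$$C\sum_{\text{dyadic }\rho'\ge\rho}n\rho^{4+\beta}\rho'^{-5}\big(n^2\rho'^{\,3+2\beta}+n\rho'^{\,3+\beta}\big)\le Cn^2\rho^{3+2\beta}.$$
The last integral is at most
$$CA|\Sigma|(B_{2\rho})+Cn_1^{1/5}\Lambda\sum_{k\ge2}2^{-5k}|\Sigma|(B_{2^k\rho}).$$

Integrate in time, divide by $\rho^{3+2\beta}$, and take the supremum over $\rho$. Since $3+2\beta<5$,
$$n(t)^2+Q(t)\le Cn_0^2+Cn_1^{1/5}Q(t)+C\int_0^t\big(1+n_1^{1/5}\Lambda^{4/5}\big)n^2 .$$
Choose $n_1=(2CL(\tau))^{-5}$. The $Q$ term is absorbed, and Gronwall's inequality gives $n^2+Q\le C'n_0^2$. If $C'n_0^2<n_1^2$, continuity extends this to $[0,1]$. ∎

## 4. Rough data lose energy

**Proposition 5.** *For each $H\in(-3/2,1)$ there is $\eta(H)>0$ with the following property. Let $v_0$ be $(H,d)$-rough, and let*
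$$\max\Big(0,\frac{2H+d}{1-H}\Big)<a\le\frac6{1-H}.$$
*If $t_0$ is small enough, the flow of Lemma 3 satisfies, on $(0,1]$,*
$$D(t)\ge100\min(t,t_0)^a,\qquad\|\Sigma\|\le D/50.\tag{9}$$

*Proof.* By (1), it suffices to rule out $D(\tau)<100\tau^a$ for $\tau\le t_0$. Suppose this inequality holds. Then (3) gives $L(\tau)\le L_0$, where $L_0$ depends only on $H$. Also $\|\Sigma\|\le2\tau^a$ on $[0,\tau]$.

In the setting of Lemma 4, test $\partial_1u_2+\partial_2u_1$ against a fixed nonnegative bump supported in $B_{1/8}(X)$. This gives $\Lambda\ge c_1A-C_1\|w\|_*$ with absolute constants $c_1,C_1>0$. Fix $A_0$ with $c_1A_0-C_1>L_0^{5/4}$, and put $A_1=8A_0$.

Next fix $\eta=\eta(H)$ so small that Lemma 4 yields $\sup_t\|w\|_*\le1$ whenever $L\le L_0$ and $n_0^2\le(A_1^2+A_1)\eta^2$.

Choose a dyadic $r$ with $A:=M\tau r^{H-1}\in[A_0,A_1]$. Then $r^{1-H}\asymp\tau$. For $x\in\mathbb T^3$, consider in units $(r,\tau)$ the trajectory starting at $x/r$. If $x\in E_r$, then $\|w(0)\|_*\le A_1\eta$.

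The flow of $\phi*u$ preserves volume. Bounding the supremum in $Q_0$ by a sum, we therefore get
$$\int_{\mathbb T^3}Q_0\,dx\le C\sum_\rho\rho^{-2\beta}\,\frac{\tau^2}{r^2}\,\tau^a\le Cr^{a(1-H)-2H}.$$
The exponent exceeds $d$. So if $t_0$ is small, depending only on $v_0,H,d,a$, some $x\in E_r$ has $Q_0\le\eta^2$.

For this $x$ we have $\|w\|_*\le1$ on $[0,1]$. Hence $\Lambda>L_0^{5/4}$ there, contradicting $L(\tau)\le L_0$. ∎

Fix such $a$, $t_0$ and $u$. Define a length scale $\ell(t)=t^\gamma$ as follows.

- In the *general case*, $\gamma=0$.
- In the *Hölder case*, where $v_0\in C^{\alpha_0}$ and $0<\alpha_0\le H$, fix $0<\alpha<\alpha_0$ and put $\gamma=1/(1-\alpha)$.

We call the units $(\ell(\tau),\tau)$ *$\tau$-units*, and write $\langle\cdot\rangle$ for the spatial mean.

**Lemma 6.** *In $\tau$-units, uniformly in $\tau\in(0,1]$, $t\in[0,1]$, $x\in\mathbb R^3$ and trajectories $X$ of $\phi*u$,*
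$$\inf_c\int_{B_2(x)}|u(t)-c|^2\le C,\qquad\int_0^1\Lambda|\Sigma|(B_2(X))\,ds\le C,\qquad D\le C.\tag{10}$$
*In the Hölder case, in the original variables, $u_{\ell(t)}(t)$ is bounded in $C^{\alpha_0}$ uniformly in $t$.*

*Proof.* If $\ell(\tau)$ is bounded below, all claims follow from (1) and the energy bound. It remains to treat small $\tau$ in the Hölder case.

Apply Lemma 4 with $A=0$ and $\beta=\alpha_0$. Every trajectory has $n_0\le C\tau\ell^{\alpha_0-1}=C\ell^{\alpha_0-\alpha}$, while $L(\tau)\le C\log(2/\tau)$ by (3). So the lemma applies for small $\tau$. Every point lies on a trajectory, which gives the first two bounds. Averaging the second over the starting point gives the third.

In the original variables, the same estimate bounds the mean oscillation of $u(\tau)$ by $Cr^{\alpha_0}$ on every ball of radius $r\ge\ell(\tau)$. Campanato's telescoping argument gives the last claim. ∎

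## 5. Replacing the stress by oscillations

Put
$$\varepsilon=a+2-2\gamma>0,\qquad N(t)=N_0t^{-\varepsilon}.$$
In the Hölder case $\varepsilon=a-\frac{2\alpha}{1-\alpha}$.

**Proposition 7.** *There is an absolute constant $K_*$ with the following property. Let $0<\omega\le t_0^a$. For all large $N_0$ there is a smooth pair $(v,R)$ on $\mathbb T^3\times(0,1]$, with $\operatorname{tr}R=0$ and $v(t)\to v_0$ in $L^2$ as $t\to0$, such that*
$$\|R\|_\infty+\big|\|v\|_2^2-\|v_0\|_2^2+\omega t^a\big|\le CN_0^{-2}t^{a+\varepsilon},\tag{11}$$
$$\|v-u_\ell\|_\infty+\ell\|\nabla v\|_\infty+\ell^2\|\nabla^2v\|_\infty+t\|\nabla R\|_\infty\le CN^{K_*}\ell/t.\tag{12}$$
*The constant $C$ is independent of $t$ and $N_0$.*

### Conventions

All objects are defined once, in the original variables. They are estimated in $\tau$-units on $1/4\le t\le1$, for arbitrary $\tau$. Constants are independent of $\tau$ and $N_0$. On such an interval $N$ varies by a bounded factor, and the energy density $t^a$ becomes comparable to $N_0/N$.

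A field is *tame* if, for each $k\ge0$, its $k$-th spatial derivatives are bounded in $\tau$-units by $C_kN^{K_k}$, with absolute exponents $K_k$.

Let $\mathcal E(t)=\|v_0\|_2^2-\omega t^a$. To prove (11) and (12), it suffices to make $R$ and $\langle|v|^2\rangle-\mathcal E$ of size $O(N^{-2})$ in $\tau$-units, with $v-\phi*u$, $\nabla v$ and $R$ tame.

The period in $\tau$-units is at most $N^C$. Summing Littlewood–Paley blocks therefore gives, for a smooth homogeneous multiplier $\mathcal T$ of order zero and any fixed $k$,
$$\|\mathcal Tf\|_\infty\le C\log N\,\|f\|_\infty+CN^{-k}\|\nabla f\|_\infty.\tag{13}$$
In particular $\mathcal T$ preserves tameness.

### Averaging a stress along the flow

Let $D_t=\partial_t+v\cdot\nabla$. For a symmetric tensor $Z$ put $z=\mathbb P\operatorname{div}Z$. Define
$$Y=Z-(\Delta^{-1}\operatorname{div}\operatorname{div}Z)\mathrm{Id},\qquad\Omega_{kj}=\Delta^{-1}(\partial_jz_k-\partial_kz_j).$$
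Then $z=\operatorname{div}Y=\operatorname{div}\Omega$. Since $\operatorname{div}v=0$ and $\Omega$ is antisymmetric,
$$(D_tz+z\cdot\nabla v)_i=\partial_j\big(D_tY_{ij}-Y_{ik}\partial_kv_j+\Omega_{kj}\partial_kv_i\big).$$
Let $\mathcal B$ be $\mathcal R\operatorname{div}$ of the matrix $\Omega_{kj}\partial_kv_i-Y_{ik}\partial_kv_j$. It is a sum of terms $\mathcal T(\nabla v\,\mathcal T'Z)$ with multipliers of order zero.

Now let $(v,R+T)$ be a pair, with $T$ symmetric and $\nabla v$ tame. For a large absolute $m$ put
$$h(t)=tN(t)^{-m},\qquad J(t)=\{s<t:\ s+h(s)>t\}.$$
Integrating along trajectories of $v$, define
$$Z(t)=\int_{J(t)}\Big(1-\frac{t-s}{h(s)}\Big)T(s)\,ds,\qquad\overline T(t)=\int_{J(t)}\frac{T(s)}{h(s)}\,ds.$$
Then $D_tZ=T-\overline T$, so
$$(v+z,\ R+\overline T-\mathcal B-z\otimes z)\ \text{ is a pair},\tag{14}$$
$$\langle|v+z|^2-|v|^2\rangle=\langle|z|^2-2Z:\nabla v\rangle.\tag{15}$$

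In $\tau$-units we have $h\asymp N^{-m}$ and $h'=O(h)$. Thus $J(t)$ is an interval of length $O(h)$, its left endpoint is $1$-Lipschitz in $t$, and the weights in $\overline T$ have total mass $1+O(h)$. Once $h\|\nabla v\|_\infty\le1$, the flow maps involved have tame Jacobian matrices, with exponents independent of $m$.

### Proof of Proposition 7

**Step 1: mollification.** Let $\delta(t)=\ell(t)/N(t)$ and $v_1=u_{\delta(t)}$. Take the radial $\psi\in C_c^\infty(B_2)$ with $\nabla\psi=-y\phi$, and put $\psi_\delta=\delta^{-3}\psi(\cdot/\delta)$. Then $\partial_\delta\phi_\delta=\delta\Delta\psi_\delta$. Hence $(v_1,R^\delta+F_1-\Sigma_\delta)$ is a pair, where
$$R^\delta=(u\otimes u)_\delta-u_\delta\otimes u_\delta\ge0,\qquad F_1=-2\delta\delta'\,\nabla^s(\psi_\delta*u).$$

The fields $v_1-\phi*u$, $\nabla v_1$, $R^\delta$ and $F_1$ do not change when a constant is added to $u$. By (10) they are therefore tame. Since $\delta'=O(1/N)$ in $\tau$-units, (10) also gives $\langle|F_1|\rangle\le C/N$. Finally,
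$$\langle|v_1|^2+\operatorname{tr}R^\delta\rangle=\langle|v_0|^2\rangle-2D.\tag{16}$$

**Step 2: a pointwise bound on the stress.** Apply (14) with $v=v_1$ and $T=-\Sigma_\delta$.

If $m$ is large, a trajectory $X_1$ of $v_1$ stays, during $J(t)$, within distance $1$ of a trajectory of $\phi*u$. So (10) gives
$$\int_{J(t)}|\nabla^k\Sigma_\delta|(X_1(s),s)\,ds\le C_kN^{3+k}.$$
Therefore $Z$ is tame with exponents independent of $m$, and $\overline T$ is tame.

The flow preserves volume and $D$ is nondecreasing. Thus (9) and (10) give
$$\langle|\overline T|\rangle\le D(t)/25,\qquad\langle|Z|\rangle\le Ch.$$
It follows that
$$\langle|Z|^2+|\nabla Z|^2\rangle\le\langle|Z|\rangle\,\|Z-\Delta Z\|_\infty\le CN^Kh,$$
with $K$ independent of $m$. Fix $m$ so large that $\langle|\mathcal B|\rangle$, $\langle|z|^2\rangle$ and the quantity (15) are $O(1/N)$.

We obtain a pair $(v_2,R^\delta+F)$ in which $v_2-v_1$ and $F$ are tame and
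$$\langle|F|\rangle\le D/25+C/N.$$
Identity (16) holds for $v_2$ up to $O(1/N)$.

**Step 3: positivity.** In the original variables put
$$R_2=R^\delta+F+\Big(\big(|F|^2+t^{2a}/N_0^2\big)^{1/2}+\sigma_0(t)\Big)\mathrm{Id},$$
where $\sigma_0$ is determined by $\langle|v_2|^2+\operatorname{tr}R_2\rangle=\mathcal E$.

We have $0\le\operatorname{tr}F+3|F|\le5|F|$. By (9), $\omega t^a\le D/100$. So (16) gives, in $\tau$-units,
$$2D-\frac D{100}-\frac D5-\frac CN\le3\sigma_0\le2D+\frac CN.$$
By (9) and (10), $N_0/(CN)\le D\le C$. Thus $0\le\sigma_0\le C$ for large $N_0$. Hence $(v_2,R_2)$ is a pair with $R_2$ tame and positive semidefinite.

**Step 4: regularity along the flow.** Apply (14) again, with $v=v_2$, $T=R_2$ and a new $m$. Now $Z/h$ is tame, with exponents independent of this $m$.

The function $\langle\operatorname{tr}R_2\rangle=\mathcal E-\langle|v_2|^2\rangle$ has time derivative $\mathcal E'-2\langle R_2:\nabla v_2\rangle$, which is bounded by a power of $N$. So for large $m$ we get a pair $(v_3,\overline R+F_3)$ with
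$$\overline R\ge0,\qquad|F_3|\le CN^{-3},\qquad\langle|v_3|^2+\operatorname{tr}\overline R\rangle=\mathcal E+O(N^{-3}).\tag{17}$$
The fields $v_3-v_2$, $\overline R$ and $F_3$ are tame.

Differentiating the average gives $|(\partial_t+v_2\cdot\nabla)\overline R|\le C\|R_2\|_\infty/h$. Consequently, for some absolute power $B\ge N^3$ of $N$,
$$|\nabla v_3|+|\overline R|+|\nabla\overline R|+|(\partial_t+v_3\cdot\nabla)\overline R|\le CB.\tag{18}$$

**Step 5: Mikado flows.** Put $q=B^2$, $\kappa=N^{-m}$ and $\mu=\kappa^{-3/2}$, with a third large absolute $m$. Call a quantity *negligible* if it is $O(B^K\kappa^{1/2})$ in $\tau$-units, with $K$ absolute and independent of $m$. For large $m$, the negligible quantities below are $O(N^{-3})$.

*Cutoffs.* Take $\zeta\in C_c^\infty(-1,1)$ with $\sum_{i\in\mathbb Z}\zeta(s-i)^2=1$. Put $\zeta_i(t)=\zeta(N(t)^m-i)$, and choose $t_i\in(0,1]$ in the support of each nonzero $\zeta_i$. In $t_i$-units this support has length $O(\kappa)$, and $|\zeta_i'|\le C/\kappa$. For the index $i$, all parameters are evaluated at $t_i$.

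Take a periodic cubic grid $(x_{ij})_j$ of mesh comparable to $\kappa$ in $t_i$-units. Take a rescaled product $\Theta_i$ of copies of $\zeta$ such that $\sum_j\Theta_i(x-x_{ij})^2=1$. Let $X_{ij}$ be the trajectory of $v_3$ through $(x_{ij},t_i)$.

Diagonalize $\overline R(x_{ij},t_i)$ and approximate its eigenvectors by rational directions. This gives
$$\overline R(x_{ij},t_i)=\sum_{l=1}^3c_I^2\,\hat k_I\otimes\hat k_I+O(B/q),\qquad I=(i,j,l),$$
with $k_I\in\mathbb Z^3$, $0<|k_I|\le2q$ and $\hat k_I=k_I/|k_I|$. Write $X_I=X_{ij}$ and
$$\Gamma_I=c_I\,\zeta_i(t)\,\Theta_i(x-X_I(t)).$$

Since $B\kappa\ll1$, each of these cutoffs meets a bounded number of the others. The derivative of $\Theta_i(x-X_I)$ along the flow of $v_3$ is $O(B)$. Together with (18), this gives
$$\sum_I\Gamma_I^2\,\hat k_I\otimes\hat k_I=\overline R+O(B^2\kappa+B^{-1}).\tag{19}$$

*Profiles.* Distinct lines of $\mathbb Rk_I+\mathbb Z^3$ are at least $1/|k_I|$ apart. Let $\varphi_I^0$ be a radial bump of radius $q^{-3}$ around these lines, normalized so that $\varphi_I=\Delta\varphi_I^0$ has $\int_{\mathbb T^3}\varphi_I^2=1$. Put
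$$U_I=-\operatorname{curl}(\varphi_I^0\hat k_I),\qquad\Xi_I=\nabla\Delta^{-1}(\varphi_I^2-1).$$
Then $\operatorname{curl}U_I=\varphi_I\hat k_I$. These profiles are constant along $k_I$, and each of their $C^k$ norms is bounded by a power of $q$.

Choose a frequency $\mu_I$ that is a power of two in the original variables and is comparable to $\mu$ in $t_i$-units. From now on evaluate the profiles at $\mu_I(x-X_I(t)-y_I)$, with shifts $y_I$ to be chosen. Set
$$A_I=\mu_I^{-1}\Gamma_IU_I,\qquad w_I=\operatorname{curl}A_I,\qquad w=\sum_Iw_I.$$

*Disjoint supports.* Suppose the cutoffs of $I$ and $I'$ meet. During their common lifetime, $X_I-X_{I'}$ varies by $O(B\kappa^2)$, which is at most $q^{-3}/\mu$ for large $m$. Hence, given $y_{I'}$, the supports of $A_I$ and $A_{I'}$ are disjoint unless $y_I$ lies within $Cq^{-3}/\mu$ of a fixed translate of
$$\mathbb Rk_I+\mathbb Rk_{I'}+\max(\mu_I,\mu_{I'})^{-1}\mathbb Z^3 .$$
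Rescale this lattice to $\mathbb Z^3$. Modulo $\mathbb Z^3$, the set is the image of the parallelogram spanned by $k_I$ and $k_{I'}$. So the forbidden shifts have density at most $Cq^{-3}q^2=C/q$.

Each index has boundedly many neighbours. We can therefore choose the shifts successively so that all the $A_I$ have disjoint supports.

*Linear errors.* We have
$$\begin{aligned}\partial_tw_I+v_3\cdot\nabla w_I+w_I\cdot\nabla v_3={}&\operatorname{curl}\big[(\partial_t+\dot X_I\cdot\nabla)A_I\big]\\&+\operatorname{div}\big[w_I\otimes(v_3-\dot X_I)\big]+\big(\operatorname{div}[A_I\times\nabla v_3^k]\big)_{k=1}^3 .\end{aligned}$$
The three square brackets are $O(B^K/(\mu\kappa))$, $O(B^K\kappa)$ and $O(B^K/\mu)$. So the right side is the divergence of a negligible matrix field.

*Quadratic errors.* By disjointness, $w\otimes w$ equals $\sum_I\Gamma_I^2\varphi_I^2\,\hat k_I\otimes\hat k_I$ up to a negligible term. Dropping the index,
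$$\Gamma^2(\varphi^2-1)=\mu^{-1}\operatorname{div}(\Gamma^2\Xi)-\mu^{-1}\Xi\cdot\nabla\Gamma^2.\tag{20}$$
The last term is negligible. Since $\Xi$ is constant along $\hat k$,
$$\operatorname{div}\big[\mu^{-1}\operatorname{div}(\Gamma^2\Xi)\,\hat k\otimes\hat k\big]=\operatorname{div}\big[\mu^{-1}(\hat k\cdot\nabla\Gamma^2)\,\hat k\otimes\Xi\big],$$
and the matrix on the right is negligible too.

Combine these facts with (17), (19) and the bounded overlap. The field $v=v_3+w$ then solves the equation of a pair with a tame, possibly nonsymmetric, stress $F_4=O(N^{-3})$. Put $R=\mathcal R\operatorname{div}F_4$. By (13), $R$ is tame and $R=O(N^{-2})$.

*Energy.* The cross term $\langle v_3\cdot w\rangle=\sum_I\langle\operatorname{curl}v_3\cdot A_I\rangle$ is negligible. By (19) and (20), $\langle|w|^2\rangle=\langle\operatorname{tr}\overline R\rangle+O(N^{-3})$. So (17) gives $\langle|v|^2\rangle=\mathcal E+O(N^{-3})$. This proves (11) and (12).

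**Step 6: the initial datum and smoothness in time.** By construction, $v-v_1$ is $\mathbb P\operatorname{div}$ of a matrix field whose mean modulus is $O(1/N)$ in $\tau$-units. In the original variables this is $O(t^{1+a})$. Hence $v(t)\to v_0$ in distributions. By (11) the norms converge, so the convergence is strong in $L^2$.

For $t>0$ and every $k$, the field $v$ is continuous in time with values in $C^k$, and $R$ is locally bounded in $C^k$. Take a locally finite smooth partition of unity $(\pi_n)$ on $(0,1]$. Let $(\cdot)^{(n)}$ denote backward mollification in time, at a scale depending on $n$. Then $v'=\sum\pi_nv^{(n)}$ forms a smooth pair with the trace-free part of
$$\sum_n\pi_n(R+v\otimes v)^{(n)}-v'\otimes v'-\mathcal R\sum_n\pi_n'\,(v^{(n)}-v).$$
If the scales are small enough, (11), (12) and the initial datum are preserved. ∎

## 6. Proof of Theorem 2

Take $(v,R)$ from Proposition 7. For $0\le c\le\omega/2$ define $\sigma$ by
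$$3\sigma(t)=\|v_0\|_2^2-ct^a-\|v(t)\|_2^2.$$
If $N_0$ is large, (11) gives
$$\omega t^a/12\le\sigma\le\omega t^a,\qquad|R|<\sigma.$$
In the general case, (I) now shows that $v_0$ is strongly wild.

In the Hölder case, choose $\alpha$ close to $\alpha_0$ and $a$ close to $\frac{2H+d}{1-H}$, so that
$$\theta<\hat\alpha:=\alpha-K_*\varepsilon.$$
Choose $\theta<\theta'<\min(1/3,\hat\alpha)$, and then $\nu$ as in (II). Put $\gamma'=\min(\varepsilon/a,\nu/2)$. Take $\omega\le\min(\delta_0,t_0^a)$. Finally take $N_0$ so large that (11) gives $|R|\le\sigma^{1+\gamma'}$. Constants may now depend on $N_0$.

We have $\ell/t=\ell^\alpha$ and $N\le N_0\ell^{-\varepsilon}$. So (12), Lemma 6 and interpolation show that $v$ is bounded in $C^{\hat\alpha}$. Hence $v\in C([0,1];C^{\theta'})$. By (11) and (12), $R(t)\to0$ in some Hölder norm. Thus the pressure is also continuous up to $t=0$.

Using (12) and $\frac d{dt}\|v\|_2^2=2\int R:\nabla v$, we get
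$$\|v\|_{C^{1,\alpha'}}\le Ct^{-1-K_*\varepsilon-\gamma\alpha'},\qquad|\sigma'|\le Ct^{a-1-K_*\varepsilon}.$$
On the other hand,
$$a(1+\nu)>\frac{2\alpha}{1-\alpha}\cdot\frac{1-\theta'}{2\theta'}>\frac\alpha{\hat\alpha}>1+K_*\varepsilon.$$
Since $\sigma\asymp t^a$, the last two hypotheses of (II) hold for small $\alpha'$. So (II) gives the required $C^\theta$ solution for every $c\in[0,\omega/2]$. ∎

## 7. Proof of Theorem 1

We use two elementary bounds. For $0<s'\le\beta$,
$$\|f(x+r\,\cdot)\|_*\le r^{s'}[f]_{C^{s'}}.\tag{21}$$
For $0\le s'<\beta$, bounding the supremum over $\rho$ by a sum gives
$$\int_{\mathbb T^3}\|f(x+r\,\cdot)\|_*^2\,dx\le Cr^{2s'}\sup_{y\ne0}\frac{\|f(\cdot+y)-f\|_2^2}{|y|^{2s'}}.\tag{22}$$

For $\varrho\ge1$ let
$$S^\varrho=\operatorname{curl}\Big(\frac{1}{2\pi}\chi(y/\varrho)\cos(2\pi y_1)\,e_3\Big).$$
This field equals $S$ on $B_\varrho$ and is supported in $B_{2\varrho}$. Each of its $C^k$ norms is bounded uniformly in $\varrho$.

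**Part (a).** Roughness is invariant under multiplication by positive constants, so assume $\lambda=1$. Write $g=g_H$. We use standard facts about Gaussian measures [Bo].

We have $\mathbb E|g(x+y)-g(x)|^2\le C|y|^{2H}$. Hence, almost surely, $g\in C^{\alpha_0}$ for all $\alpha_0<H$. By Theorem 2 with $\alpha_0\uparrow H$, it suffices to show that $f+g$ is almost surely $(H,0)$-rough.

Since $\beta>H$, the same increment bound gives $\mathbb E\|g(x+r\,\cdot)\|_*^2\le Cr^{2H}$. Fix $M\ge8[f]_{C^H}/\eta$ so large that the symmetric event
$$\|g(x+r\,\cdot)\|_*\le\eta Mr^H/4$$
has probability at least $1/2$ for all $x$ and $r$.

Let $h$ be the periodization of $Mr^HS^\varrho((\cdot-x)/r)$. For a fixed large $\varrho$ and all small $r$,
$$\Big\|\frac{h(x+r\,\cdot)}{Mr^H}-S\Big\|_*\le C\varrho^{-\beta}\le\frac\eta8.$$
The squared Cameron–Martin norm of $h$ is comparable to
$$M^2r^3\sum_k|rk|^{2H+3}\,|\widehat{S^\varrho}(rk)|^2,$$
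which is bounded uniformly in $r$. Translation by $h$ multiplies the probability of a symmetric set by at least $\exp(-\frac12\|h\|_{CM}^2)$. Therefore
$$F_{x,r}:=\Big\|\frac{(f+g)(x+r\,\cdot)}{Mr^H}-S\Big\|_*\le\frac\eta2$$
with probability at least some $c>0$ independent of $x$ and $r$.

Put $Y_r=\int_{\mathbb T^3}(1-F_{x,r}/\eta)_+\,dx$. Then $|E_r|\ge Y_r$ and $\mathbb EY_r\ge c/2$.

Fix $s'\in(H,\beta)$. The Cameron–Martin norm controls the $H^1$ norm. So by (22), $Y_r$ is Lipschitz in Cameron–Martin directions, with constant $Cr^{s'-H}$. The Gaussian Poincaré inequality gives $\operatorname{Var}Y_r\le Cr^{2(s'-H)}$, which is summable over dyadic $r$. By Chebyshev's inequality and Borel–Cantelli, almost surely $|E_r|\ge c/4$ for all small dyadic $r$. This proves (a).

**A deterministic rough field.** Let $0\le d<3$ and $-d/2<H<1$. Put
$$r_j=2^{-j},\qquad x_j=e_1/j,\qquad\varrho_j=j^{-3}r_j^{d/3-1}\to\infty,$$
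$$g(x)=\sum_{j\ge j_0}r_j^H\,S^{\varrho_j}\Big(\frac{x-x_j}{r_j}\Big).$$
For large $j_0$ the terms have disjoint supports in $\mathbb T^3$. The $j$-th term has $W^{s,p}$ norm at most $Cr_j^{H-s+d/p}$. In particular $g\in L^2$. If $H>0$, then $g\in C^H$.

Let $G_j$ be the set of $x\in B_{\varrho_jr_j/2}(x_j)$ for which $(x-x_j)_1/r_j$ is within $\eta/(4\pi)$ of an integer. Then $|G_j|\ge cj^{-9}r_j^d$. We claim that, for large $j$,
$$\|r_j^{-H}g(x+r_j\,\cdot)-S\|_*\le\eta/2\qquad(x\in G_j).\tag{23}$$
There are three ranges of $\rho$ in the seminorm.

- If $\rho\le\varrho_j/2$, the difference is pointwise at most $\eta/2$.
- If $\varrho_j/2<\rho\le j^{-3}/r_j$, only the $j$-th term of $g$ is seen. The contribution is $O(\varrho_j^{-\beta})$.
- For larger $\rho$, the contribution is $O(\varrho_j^{-\beta}+j^Cr_j^{\beta-H}\|g\|_2)$.

The last two bounds tend to zero, which proves (23).

**Part (b).** Take $d=0$. Let $f$ be smooth, $\lambda>0$ and $\|h\|_{C^H}<\lambda\eta/4$. Apply (21) to $h$ with $s'=H$, and to $f$ with $s'=\beta$. Together with (23), this shows that $f+\lambda g+h$ is $(H,0)$-rough with $M=\lambda$. Theorem 2 applies with $\alpha_0=H$. The union of these open balls, over all $f$ and $\lambda$, is the required set.

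**Part (c).** Since $s<1+3/p$, we can choose $d\in(0,3)$ and $H$ with
$$s-d/p<H<\min(s,1).$$
Then $H>-d/2$ and $g\in W^{s,p}$. Let $z$ be uniformly distributed on $\mathbb T^3$. Translation is continuous in $W^{s,p}$, so the law of $g(\cdot-z)$ is compactly supported.

Fix $f\in W^{s,p}$. Then (22) has a finite right side for some $s'>H$: take $s'=0$ if $H<0$, and $H<s'<\min(s,\beta)$ otherwise. So the set
$$V_j=\{x:\ \|f(x+r_j\,\cdot)\|_*>\eta r_j^H/2\}$$
has measure at most $Cr_j^{2(s'-H)}$.

By Fubini's theorem and Markov's inequality, $V_j$ covers more than half of $z+G_j$ with probability at most $2|V_j|$. These probabilities are summable. By (23) and Borel–Cantelli, $f+g(\cdot-z)$ is almost surely $(H,d)$-rough with $M=1$.

The set of data with this property is Borel, because the seminorm defining $E_r$ is continuous in $(x,v_0)\in\mathbb T^3\times L^2$. It is therefore prevalent, and Theorem 2 gives the first assertion.

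For the second assertion, let $0<s<1$ and take
$$d=\frac1p,\qquad H=s-\frac1{2p^2},\qquad\alpha_0=s-\frac4p.$$
For large $p$ we have $W^{s,p}\subset C^{\alpha_0}$. As $p\to\infty$, the bound on $\theta$ in Theorem 2 tends to $\min(s,1/3)$. ∎
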